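\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathfrak B}
\newcommand{\e}{\mathfrak e}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\bk}{\mathbf k}
\newcommand{\bj}{\mathbf j}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
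\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\title{Nichols Algebras, Hurwitz Schemes and Malle's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cZ_{G,N}(\F_q,X)$ count the extensions of $\F_q(t)$ with Galois group $N$, geometric Galois group $G$ of order prime to $q$, and discriminant less than $X$. T\"urkelli found its order of growth under a point-counting heuristic, and Landesman and Levy confirmed his prediction for sufficiently large $q$. We prove it for $q>\gamma^2$, where $\gamma$ is the growth rate of the Nichols algebra of the elements of minimal index in $G$. The only other requirement is that one suitable extension exists, and this is automatic if the quotient of $G$ by those elements is solvable. When the Nichols algebra is finite-dimensional, the result covers every $q$ prime to $|G|$. For $S_d$ it covers $q>(d-2)^2$.
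\end{abstract}

\section{Introduction}

Let $N\le S_n$ be transitive, let $G\ne1$ be a normal subgroup with cyclic quotient, and let $q$ be a power of a prime $p\nmid|G|$. Write $K=\F_q(t)$ and let $\Gamma_K$ be its absolute Galois group. The \emph{geometric image} of a continuous homomorphism on $\Gamma_K$ is the image of the absolute Galois group of $\bar\F_q(t)$. An \emph{$N_G$-extension} is a surjection $\rho:\Gamma_K\to N$ with geometric image $G$. It determines a generator $\tau$ of $N/G$, the image of Frobenius, and a field of degree $n$ over $K$. Let $\cZ_\tau(X)$ be the number of $\rho$ with given $\tau$ for which the discriminant of this field has norm less than $X$. Put $\cZ_{G,N}(\F_q,X)=\sum_\tau\cZ_\tau(X)$. Counting fields instead of surjections changes this by a bounded factor.

The index $\ind(g)$ of a permutation is $n$ minus its number of orbits. Let $c$ be the set of elements of least index in $G-\{1\}$, and let $a(G)$ be the reciprocal of that index. Let $b_\tau$ be the number of orbits of $C\mapsto\tau^{-1}C^q\tau$ on the $G$-conjugacy classes in $c$, and let $b(G,N,\F_q)=\max_\tau b_\tau$.

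Malle's conjecture \cite{Mal} can predict the wrong power of the logarithm, as Kl\"uners \cite{Kl} discovered. Building on Ellenberg and Venkatesh \cite{EV}, T\"urkelli \cite[Theorem 1.2]{Tu} explained this over function fields by the formula
\begin{equation}\label{eq:T}
\cZ_{G,N}(\F_q,X)\asymp X^{a(G)}(\log X)^{b(G,N,\F_q)-1}.
\end{equation}
He assumed that $p\nmid|N|$, that $G$ has a complement in $N$, and, as a heuristic, that a geometrically connected Hurwitz scheme of dimension $d$ has $q^d$ points.

Unconditional results for general groups have required large $q$. Ellenberg, Tran and Westerland \cite{ETW} obtained the upper bound up to a power of $\log X$. Landesman and Levy \cite{LL1} proved T\"urkelli's prediction for $q$ beyond a constant that comes from the slope of homological stability. In the same regime they found the leading constant for $S_d$ \cite{LL2}, Santens \cite{San} found it for geometrically connected covers when $c$ generates $G$ modulo its centre, and Ma \cite{Ma} improved the stable ranges. Results valid for all $q$ concern special groups, such as abelian groups \cite{Wr} and $S_d$ with $d\le5$ \cite{BSW}.

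Our range of $q$ is governed by the following invariant. Let $V$ have basis $x_g$, $g\in c$, with braiding $x_g\otimes x_h\mapsto x_{ghg^{-1}}\otimes x_g$. For $u\in S_k$ let $T_u$ be the action on $V^{\otimes k}$ of the positive braid given by a reduced word for $u$. The \emph{Nichols algebra} $\B=\bigoplus_k\B_k$ and its growth rate are
\[
\B_k=V^{\otimes k}\Big/\ker\sum_{u\in S_k}\operatorname{sgn}(u)T_u,\qquad \gamma(c)=\lim_{k\to\infty}(\dim\B_k)^{1/k}.
\]
Thus $\gamma(c)=0$ if $\B$ is finite-dimensional. The definition applies to any \emph{closed} set, by which we mean a nonempty subset of $G-\{1\}$ stable under $N$-conjugation and under powers prime to $|G|$.

\begin{thm}\label{main}
Suppose that $q$ is prime to $|G|$ and $q>\gamma(c)^2$.
\begin{enumerate}
\item[(i)] For each generator $\tau$ of $N/G$, either $\cZ_\tau$ is identically zero or
\[
\cZ_\tau(X)\asymp X^{a(G)}(\log X)^{b_\tau-1}.
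\]
The ratio of the two sides converges when $X=q^R$ and $R\to\infty$ in any residue class modulo a suitable integer.
\item[(ii)] Suppose that $G/\langle c'\rangle$ is solvable for some closed set $c'$ with $q>\gamma(c')^2$; one may take $c'=c$ if $G/\langle c\rangle$ is solvable. Then no $\cZ_\tau$ is identically zero, and \eqref{eq:T} holds.
\end{enumerate}
\end{thm}

\begin{cor}\label{allq}
Suppose that the elements of $c$ commute, or that they are transpositions generating a group whose orbits have size at most $5$. Then Theorem \ref{main}(i) holds for every $q$ prime to $|G|$. If $G/\langle c\rangle$ is solvable, then \eqref{eq:T} holds for every such $q$.
\end{cor}

This includes Kl\"uners' group $C_3\wr C_2$, and $G=S_5\wr H$ for every solvable transitive group $H$.

\begin{cor}\label{ranges}
Formula \eqref{eq:T} holds for $q$ prime to $|G|$ in each of the following cases.
\begin{enumerate}
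\item[(a)] $G/\langle c\rangle$ is solvable and $q>(\mu-1)^2$, where $\mu$ is the largest size of a connected component of the graph on $c$ that joins noncommuting elements.
\item[(b)] $G=N=S_d$ in degree $d$, and $q>(d-2)^2$.
\item[(c)] $G$ and $N$ are arbitrary, and $q>(|G|-2)^2$.
\end{enumerate}
\end{cor}

One would like \eqref{eq:T} for all groups and all $q$ prime to $|G|$. We do not prove this. It would solve the regular inverse Galois problem over $\F_q$ for groups of order prime to $p$. For $q\le\gamma(c)^2$ our bound on the middle cohomology no longer falls below the main term.

The proof replaces the Hurwitz scheme by its intersection complex, which allows branch points to collide. The Betti numbers of this complex are controlled by $\gamma(c)$. A sieve then removes the collisions, and a bound for the number of covers with a given branch locus makes the sieve converge.

Several ideas come from earlier work. The link between quantum shuffle algebras and Malle's conjecture is from \cite{ETW}. The link between Nichols algebras and intersection complexes is due to Kapranov and Schechtman \cite{KS}, and Sawin \cite{Saw} used such complexes in rank one to define Dirichlet series. The harmonic weights in Section 2 come from the jet differentials of Green--Griffiths and Demailly \cite{GG,De}. Interpolation with extra derivatives is used in a similar way for list decoding in \cite{BCPZZ}. Fibring over the quotient by $\langle c\rangle$ follows \cite{ALOWW}. Passing to a central cover to control components follows \cite{FV,EV,Tu}; our cover is a quotient of the group that carries the lifting invariant \cite{Wo}.

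Section 2 treats covers with a given branch locus. Section 3 introduces the Hurwitz schemes and bounds their intersection cohomology. Section 4 counts points by means of their components. Section 5 proves the theorem and its corollaries.

\section{Covers with a Given Branch Locus}

This section proves the following estimate, which needs no lower bound on $q$.

\begin{thm}\label{fibre}
Fix $q$, $r$ and $\epsilon>0$. If $S$ is a set of places of $K$ of total degree $m$, the number of tame homomorphisms $\Gamma_K\to S_r$ unramified outside $S$ is $O_{q,r,\epsilon}(e^{\epsilon m})$.
\end{thm}

\begin{proof}
It suffices to obtain the bound $e^{O(\epsilon m)}$ for $\epsilon<1$ and $m$ large in terms of $\epsilon$. Constants without a subscript depend only on $q$ and $r$.

\emph{Step 1: a normal form.} Adjoin to $K$ a root $x$ of $t$ whose order is the prime-to-$p$ part of $r!$, and make a suitable constant extension of bounded degree. Restriction to the resulting field is boundedly many-to-one and multiplies $m$ by at most a constant. We may therefore assume that $K=\F_q(x)$ and that our homomorphisms are trivial on the decomposition groups at $0$ and $\infty$.

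A homomorphism defines an \'etale $K$-algebra of degree $r$, with embeddings $\sigma_a$ into $K^{\rm sep}$. Its ring of integers over $\F_q[x]$ has a basis $y_1,\dots,y_r$ such that the $x^{-d_b}y_b$ form an integral basis at $\infty$. Here $0\le d_1\le\dots\le d_r\le rm$. Write $x^d$ for the diagonal matrix with entries $x^{d_b}$, and put $Y=(\sigma_a(y_b))\,x^{-d}$. The Galois group permutes the rows of $Y$.

At a fixed place above $0$, write $(\sigma_a(y_b))=C_0g$ with $C_0\in GL_r(\F_q)$ and $g\equiv1\bmod x$. For $b<b'$ and $1\le i\le d_{b'}-d_b$ we may add a multiple of $x^iy_b$ to $y_{b'}$. Doing so in order of increasing $i$, we arrange that $g_{bb'}$ has order greater than $d_{b'}-d_b$. Then
\[
Y=C_0x^{-d}g',\qquad g'=x^dgx^{-d}\in GL_r(\F_q[[x]]).
\]
Put $T=\lceil\epsilon m\rceil$. Fix $d$, $C_0$, the truncation $g_0$ of $g'$ modulo $x^T$, and the cycle types of inertia on $S$. Since $S$ contains $o(m)$ places, there are $e^{O(\epsilon m)}$ choices. Let $\Sigma$ be the set of matrices $Y$ for one choice.

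At any place above $s\in\bar\F_q$, with $z=x-s$, tameness gives
\begin{equation}\label{eq:local}
Y=Cz^{\beta_s}g,\qquad g\in GL_r(\bar\F_q[[z]]).
\end{equation}
Here $C$ belongs to a fixed finite set of constant matrices, and the diagonal exponent $\beta_s$ is the same for all $Y\in\Sigma$. We have $\beta_0=-d$, and $g\equiv g_0\bmod x^T$ when $s=0$. For $s\ne0$, an inertia cycle of length $l$ contributes the exponents $0,1/l,\dots,(l-1)/l$. At infinity $Y$ and $Y^{-1}$ are integral. Thus $\sum_s\|\beta_s\|\ll m$, and the product formula for $\det Y$ gives $\sum_s\tr\beta_s=0$.

\emph{Step 2: auxiliary polynomials.} Let $L=p^A$, with $A$ to be chosen in terms of $\epsilon$. Introduce $D=r^2L$ variables standing for the Hasse derivatives $Y_{ab}^{(i)}$, $0\le i<L$. Give $Y_{ab}^{(i)}$ weight $i+1$. Let $\cM$ be the set of monomials of weight at most $h(D+1)$, and let $\operatorname{sl}(\mathfrak m)$ be $h(D+1)$ minus the weight of $\mathfrak m$.

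As $h\to\infty$, the rescaled exponents of a uniformly random $\mathfrak m\in\cM$ become uniform on a simplex. In this limit, the exponent of a variable of weight $w$, divided by $h$, has mean $1/w$ and variance at most $1/w^2$. Distinct exponents are negatively correlated. Since $\sum1/w^2=O(1)$, we can fix $h$, depending on $L$, so that for every set $I$ of variables
\begin{equation}\label{eq:conc}
\mathbb E\,\operatorname{sl}(\mathfrak m)\ll h,\qquad
\mathbb E\Big|\deg_I\mathfrak m-h\sum_{j\in I}\frac1{w_j}\Big|\ll h.
\end{equation}
The constants do not depend on $L$. Put $\Lambda=h\sum_{i=1}^L1/i$.

Consider the polynomials $P=\sum_{\mathfrak m\in\cM}p_{\mathfrak m}(x)\mathfrak m$ with $p_{\mathfrak m}\in\bar\F_q[x]$ of degree less than $\kappa mh$. Substitute \eqref{eq:local}, treating the derivatives of $g$ as indeterminates:
\[
Y^{(i)}=C\sum_{j\le i}\binom{\beta_s}{j}z^{\beta_s-j}g^{(i-j)}.
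\]
The coefficient of $\mathfrak m(g)$ has order at least $\sum_a\beta_{s,a}\deg_{\text{row }a}\mathfrak m-\operatorname{sl}(\mathfrak m)$. We require it to have order at least $r\Lambda\tr\beta_s$. By \eqref{eq:conc}, imposing this for all $C$ and all $s\in S\cup\{0\}$ costs $O(mh|\cM|)$ linear conditions.

At $s=0$, substitute further $g=g_0+x^Tu$. The coefficient of $\mathfrak m(u)$ has order at least $r\Lambda\tr\beta_0+T\deg\mathfrak m-\operatorname{sl}(\mathfrak m)$. We require order at least $r\Lambda\tr\beta_0+Tr^2\Lambda$, which costs $O(Th|\cM|)$ further conditions.

For a sufficiently large $\kappa=O(1)$, the resulting space $\mathcal V$ has dimension at least $\frac12\kappa mh|\cM|$. For any monomial order, at least half of $\cM$ therefore occurs among the leading monomials of $\mathcal V$.

\emph{Step 3: vanishing to high order.} Let $P\in\mathcal V$ and $Y\in\Sigma$. Put $Y_u=Y(1+x^Tu)$, where $u$ is a matrix over $\bar\F_q[x]$ of degree less than $L$. The local lower bounds just imposed hold for $P(Y_u)$. As $\bar\F_q$ is infinite, they hold for each coefficient of $P(Y_u)$, viewed as a polynomial in the coefficients of $u$. These lower bounds add up to $Tr^2\Lambda$. The coefficient of a monomial of degree $j$ has poles of order at most $\kappa mh+j(T+L)$ above infinity. By the product formula it vanishes when
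\[
j<\mu:=\frac{Tr^2\Lambda-\kappa mh}{T+L}=r^2\Lambda-O(h/\epsilon).
\]
The map from the coefficients of $u$ to $(Y_u^{(i)})_{i<L}$ is an invertible affine map over $\bar K$. Hence $P$ vanishes to order at least $\mu$ at the jet of $Y$.

\emph{Step 4: counting.} Let $Z\subset\bar K^D$ be the locus where every $P\in\mathcal V$ vanishes to order at least $\mu$. By B\'ezout's inequality, its irreducible components have total degree $O_\epsilon(1)$. Fix a component. Order the variables by increasing $i$, and let $I$ consist of those that are transcendental, on the component, over their predecessors. Use the lexicographic order in which later variables dominate.

A polynomial whose leading monomial involves only $I$ cannot vanish on the component, by induction on its last variable. It follows that the leading monomial of each nonzero $P\in\mathcal V$ has degree at least $\mu$ outside $I$: otherwise the corresponding Hasse partial derivative of $P$ would be such a polynomial. This holds for half of $\cM$. Applying \eqref{eq:conc} to the complement of $I$, we obtain
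\[
\sum_{a=0}^Ap^{-a}\,\#\{j\in I:w_j\le p^a\}\le2\sum_{j\in I}\frac1{w_j}\ll\frac1\epsilon.
\]
Take $A$ to be a large multiple of $\epsilon^{-2}$. For some $Q=p^a\le L$, the projection of the component to the derivatives of order less than $Q$ then has dimension at most $\epsilon Q$.

The multiplication table of the basis $(y_b)$ is a vector $f\in\F_q[x]^{r^3}$ of degree at most $2rm$. It is a rational function of $Y$ over $K$, of bounded degree, with denominator $\det Y$. Write $f=\sum_{i<Q}x^if_i(x^Q)$. The vector $(f_i(x^Q))_i$ is a $K$-linear function of $(f^{(i)})_{i<Q}$. It therefore lies on a variety of dimension at most $\epsilon Q$ and degree $O_\epsilon(1)$. Its coordinates lie in a set $B$ of size at most $q^{2rm/Q+1}$. A variety of dimension $\delta$ has at most its degree times $|B|^\delta$ points with coordinates in $B$. So there are $O_\epsilon(q^{2r\epsilon m})$ tables. A table determines the homomorphism up to conjugacy.
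\end{proof}

\section{Hurwitz Schemes of Lifting Problems}

In this section and the next we forget the permutation representation. We fix a finite group $N$, normal subgroups $1\ne M\le G$, a generator $\tau$ of the cyclic group $N/G$, and $q$ prime to $\nu=|G|$. We also fix a union $c\subset M-\{1\}$ of $G$-conjugacy classes such that
\[
\langle c\rangle=M,\qquad\tau^{-1}c^q\tau=c,\qquad q>\gamma(c)^2.
\]
Unless stated otherwise, constants depend only on these data and on $\epsilon$. Tame inertia generators are normalized by a fixed compatible system of roots of unity.

\begin{dfn}
A \emph{lifting problem} $\cP=(\pi,S,\xi)$ consists of
\begin{enumerate}
\item[(i)] a surjection $\pi:\Gamma_K\to N/M$ with geometric image $G/M$, sending Frobenius to $\tau$ in $N/G$;
\item[(ii)] a finite set of places $S\ni\infty$ outside which $\pi$ is unramified;
\item[(iii)] for each $v\in S$, a lift $\xi_v$ to $N$ of the restriction of $\pi$ to the decomposition group, taken up to $M$-conjugacy.
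\end{enumerate}
Put $m=\deg S$ and $U=\mathbb P^1-S$. A \emph{solution} is a lift $\rho:\Gamma_K\to N$ of $\pi$ that agrees with the $\xi_v$ and whose nontrivial inertia generators over $U$ lie in $c$. Its \emph{type} $\bk=(k_C)$ records the number of geometric branch points in $U$ belonging to each $G$-class $C\subset c$. We write $k=|\bk|=\sum k_C$ and
\[
A_\cP(\bk)=|M|^{-1}q^{-k}\,\#\{\text{solutions of type }\bk\}.
\]
\end{dfn}

The type of a solution is \emph{rational}, meaning invariant under $C\mapsto\tau^{-1}C^q\tau$. Types in counting functions are understood to be rational. Theorem \ref{fibre} gives
\begin{equation}\label{eq:weak}
A_\cP(\bk)\ll e^{\epsilon(k+m)}.
\end{equation}
We write $\cP(E,\xi)$ for the problem obtained by adding a set $E$ of places of $U$, with local lifts $\xi$.

A lift is called \emph{surjective} if its geometric image is $G$. A problem is \emph{full} if $S$ contains places of degree divisible by $|N|$ at which the $\xi_v$ are unramified and whose Frobenius images meet every $N$-class in $G$. Every lift that agrees with the $\xi_v$ of a full problem is surjective. Indeed, its geometric image contains conjugates of these Frobenius images and is normalized by a subgroup that maps onto $N/G$. It therefore meets every $G$-class, and equals $G$ by Jordan's theorem.

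A \emph{framing} of a solution is a choice of isomorphism with $\xi_v$ at each $v\in S$. Framed solutions have no automorphisms. By the theory of tame covers \cite{We}, they are the $\F_q$-points of a finite \'etale scheme $\cH_\cP(\bk)$ over the configuration space $\Conf_kU$. Thus
\[
|\cH_\cP(\bk)(\F_q)|=q^kA_\cP(\bk)\prod_{v\in S}|\Aut\xi_v|,
\]
where $\Aut\xi_v$ is the centralizer of $\xi_v$ in $M$. Since $p\nmid|G|$, this cover lifts geometrically to characteristic zero. Its geometric fibre is the set of tuples
\begin{equation}\label{eq:tuples}
(g_1,\dots,g_k;a_1,\dots,a_{m-1})\in c^k\times M^{m-1},\qquad g_1\cdots g_k\prod_la_lh_la_l^{-1}=h_\infty,
\end{equation}
of type $\bk$, with the usual braid action. The elements $h_l,h_\infty\in G$ are fixed by the local lifts.

Fix $\bar{\mathbb Q}_\ell\cong\C$. Let $\mathcal L$ be the direct image of the constant sheaf from $\cH_\cP(\bk)$. Let $\cK$ be its intersection complex on $\Sym^kU$, shifted so that it restricts to $\mathcal L$. It is pure of weight zero \cite{BBD}. With traces on complexes taken with alternating signs, define
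\[
I_\cP(\bk)=q^{-k}\prod_{v\in S}|\Aut\xi_v|^{-1}\sum_{D\in\Sym^kU(\F_q)}\tr(\Frob\mid\cK_D).
\]

The local model is the Hurwitz space of pointed, possibly disconnected $M$-covers of $\mathbb A^1$, with fibre $c^j$. Let $\cK_j$ be its intersection complex on $\Sym^j\mathbb A^1$. Let $W_j=\bigoplus_iW_j^i$ be the stalk cohomology at $j\cdot0$. By contraction, this is also $H^*(\Sym^j\mathbb A^1,\cK_j)$. It is graded by the type of a tuple and by its product.

A local lift $\xi$ at a place $v$ of $U$ of degree $d$ is a pair $(g,\sigma)$. Here $g\in M$, the element $\sigma\in N$ lifts $\pi(\Frob_v)$, and $\sigma g\sigma^{-1}=g^{|v|}$, where $|v|=q^d$. Twisting the $q^d$-Frobenius by $\sigma$ gives an operator $F_\sigma$ on $W_j$. For $|\bj|=jd$, let $\omega_v(\xi,\bj)$ be its trace on the part with product $g$ and with type whose $d$ Frobenius translates sum to $\bj$.

\begin{lemma}\label{factor}
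For $D=\sum j_vv$,
\[
\tr(\Frob\mid\cK_D)=\sum_\rho\ \sum_{\substack{\sum\bj_v=\bk\\|\bj_v|=j_v\deg v}}\ \prod_{v\in D}\omega_v(\rho|_v,\bj_v),
\]
where $\rho$ runs over isomorphism classes of framed lifts unramified outside $S\cup D$.
\end{lemma}

\begin{proof}
Consider a configuration specializing to $D$. By tame patching \cite{HS,We}, a lift branched along it consists of a lift outside the residue discs of the points of $D$ and an extension over each disc. As $p\nmid|G|$, the first datum is equivalent to a lift $\rho$ on $U_{\bar\F_q}-D$. An extension over a disc is a point of the local model with the boundary cover prescribed by $\rho$. Thus, over the strict localization at $D$, the Hurwitz scheme is a disjoint union over $\rho$ of products of local models. This description is functorial, hence compatible with Frobenius. Intersection complexes commute with external products. Only the Frobenius-fixed $\rho$ contribute to the trace, and Frobenius permutes the factors above each $v$ cyclically. This gives the formula.
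\end{proof}

We now bound the cohomology. Choose $0<\delta<1/4$ so that $\theta=q^{2\delta-1/2}$ satisfies $\theta\gamma(c)<1$. Then $\theta<1$, and $\B(\theta)=\sum_j\dim\B_j\,\theta^j$ is finite. We use the following result of Kapranov and Schechtman \cite[\S3.3]{KS}: over $\C$,
\begin{equation}\label{eq:KS}
R\Gamma_{\Sym^j\mathbb R}(\Sym^j\C,\cK_j)\cong\B_j[-j],\qquad W_j^i\cong\operatorname{Tor}^\B_{j-i}(\C,\C)_j.
\end{equation}
In particular $W_j^i=0$ for $i\ge j\ge1$.

\begin{prop}\label{betti}
For every $\epsilon>0$ there is a constant $C$ such that
\[
\sum_i\dim W_k^i\,\theta^i\le Ce^{\epsilon k},\qquad
\sum_i\dim H_c^{2k-i}(\Sym^kU_{\bar\F_q},\cK)\,\theta^i\le C^me^{\epsilon k}.
\]
\end{prop}

\begin{proof}
\emph{Reduction to $\C$.} Let $\jmath:\Conf_kU\to\Sym^kU$ and $u:\Sym^kU\to\mathbb P^k$ be the affine open immersions. Then $u_!\cK[k]$ is the perverse image of $u_!\jmath_!\mathcal L[k]\to u_!R\jmath_*\mathcal L[k]$. Over the Witt vectors both complexes are locally acyclic. To see this, compactify the ordered configuration space with a relative normal crossings boundary, along which $\mathcal L$ is tame, and push forward to $\mathbb P^k$. Nearby cycles are perverse exact, so they take the generic fibre's $u_!\cK$ to the special fibre's. By proper base change we may compute over $\C$. The case $U=\mathbb A^1$ also covers $W_k$, by duality.

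\emph{Cutting along arcs.} Cut a surface into discs along disjoint properly embedded arcs. Filter its symmetric power by the number of points on the arcs, and take local cohomology. Near a stratum the complex is a sum of external products. By \eqref{eq:KS}, an arc carrying $j$ points contributes a factor $\B_j[-j]$ to the graded piece. Each disc contributes its own cohomology.

Cutting $U$ along $m-1$ arcs leaves one disc. By duality and \eqref{eq:tuples}, the second sum is therefore at most $(|M|\B(\theta))^{m-1}\max_{j\le k}f(j)$, where $f(j)=\sum_i\dim W_j^i\theta^i$. It remains to prove that $\lambda=\limsup f(k)^{1/k}$ is at most $1$.

The bar complex in \eqref{eq:KS} gives $\dim W_k^i\theta^i\le B^{k-i}$ with $B=\B(\theta)/\theta$. So $\lambda$ is finite. Suppose $\lambda>1$, and choose $0<\eta<1$ with $B^\eta<\lambda$. Degrees $i>(1-\eta)k$ contribute at most $kB^{\eta k}$ to $f(k)$.

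\emph{A restriction theorem.} Fix a large integer $P$, put $h=\lfloor\eta k/P\rfloor$, and choose distinct points $x_1,\dots,x_h\in\C$. For a nonempty set $T$ of indices, consider the stratum of divisors having multiplicity exactly $k_z$ at $x_z$ for each $z\in T$. Restrict $\cK_k$ to it and extend by zero. The cohomology of the resulting complex is
\begin{equation}\label{eq:stratum}
\bigotimes_{z\in T}W_{k_z}\otimes(\B^{\otimes(|T|-1)})_j[-j],\qquad j=k-\sum_{z\in T}k_z.
\end{equation}
Indeed, cut along $|T|-1$ arcs separating the $x_z$. The cohomology of each disc is the stalk at the divisor supported at its point $x_z$, by contraction. This stalk is zero unless the disc carries exactly $k_z$ points.

Let $O_z$ be the open set where the multiplicity at $x_z$ is less than $P$. By \eqref{eq:stratum}, the extension by zero from $\bigcap_{z\in T}O_z$ has cohomology in degrees at least $k-|T|(P-1)$. The \v Cech resolution shows that the extension by zero from $\bigcup O_z$ has cohomology in degrees greater than $k-hP$. Hence
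\[
W_k^i\hookrightarrow H^i\big(\{D\ge P(x_1+\dots+x_h)\},\cK_k\big)\qquad\text{for }i\le(1-\eta)k.
\]
The braid group of the $x_z$ acts on the target and fixes the image. So $\dim W_k^i$ is at most the composition multiplicity of the trivial representation in the degree $i$ part of the sum of the spaces \eqref{eq:stratum}, taken with $T=\{1,\dots,h\}$ and all $k_z\ge P$.

\emph{Bounding this multiplicity.} Each $W_j^i$ is a Yetter--Drinfeld module over $M$, that is, an $M$-graded space with a compatible action of $M$. Write $W_j^i=\bigoplus_\alpha S_\alpha\otimes E_{j,i,\alpha}$. The $S_\alpha$ are the finitely many simple modules, and $\dim S_\alpha\le|M|$.

Filter the restriction of $\cK_k$ to a stratum by perverse cohomology. Its graded pieces are intersection complexes of sums of the local systems $\bigotimes W_{k_z}^{i_z}\otimes V^{\otimes j}$. Braids act on these by the Yetter--Drinfeld braiding, with Koszul signs. A sequence of labels $(k_z,i_z,\alpha_z)$ therefore contributes, in degree $j+\sum i_z$, a space
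\[
\mathcal O\otimes\bigotimes_zE_{k_z,i_z,\alpha_z},\qquad\dim\mathcal O\le|M|^h\dim(\B^{\otimes(h-1)})_j.
\]
The stabilizer of the label sequence acts on the last tensor product only by signed permutations of factors with equal labels. By Frobenius reciprocity, it suffices to bound the multiplicity for this stabilizer.

Call $z$ \emph{small} if $k_z\le4P/\eta$. For large $k$, at least $h/2$ indices are small. There are $O_P(1)$ small labels, and their spaces $E$ have dimension $O_P(1)$. By Schur--Weyl duality, each irreducible representation occurs at most $k^{O_P(1)}$ times in the product of the small factors. Tensor products of semisimple representations are semisimple in characteristic zero. The multiplicity we want is therefore at most
\[
k^{O_P(1)}\dim\mathcal O\prod_{z\text{ not small}}\dim E_{k_z,i_z,\alpha_z}.
\]

Choose $\lambda_1>\lambda$ with $\lambda_1^{1-\eta/2}<\lambda$; then $f(j)\ll\lambda_1^j$. The indices that are not small have $\sum k_z\le k-Ph/2$. Summing over labels gives
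\[
\sum_{i\le(1-\eta)k}\dim W_k^i\theta^i\le k^{O_P(1)}\binom{k+h}{h}(C'P)^h\lambda_1^{k-Ph/2},
\]
with $C'$ independent of $P$. Thus $\lambda\le\max\big(B^\eta,\,e^{O(\log P/P)}\lambda_1^{1-\eta/2}\big)$. For large $P$ this is a contradiction.
\end{proof}

Finally we relate $A$ and $I$. A \emph{collision datum} $\e$ is a finite set $E$ of places of $U$, with local lifts $\xi_v$ and types $\bj_v$ satisfying $|\bj_v|=j_v\deg v$ and $j_v\ge2$. Put $\bj=\sum\bj_v$, $\cP(\e)=\cP(E,\xi)$ and $\omega(\e)=q^{-|\bj|}\prod\omega_v(\xi_v,\bj_v)$.

\begin{lemma}\label{sieve}
We have
\[
I_\cP(\bk)=\sum_\e\omega(\e)A_{\cP(\e)}(\bk-\bj),\qquad
A_\cP(\bk)=\sum_\e(-1)^{|E|}\omega(\e)I_{\cP(\e)}(\bk-\bj),
\]
and $\sum_\e|\omega(\e)|q^{\delta|\bj|/3}\ll1$. In particular, \eqref{eq:weak} holds for $I$.
\end{lemma}

\begin{proof}
The first identity is Lemma \ref{factor}, with the places of multiplicity one separated from the others. The second follows by inclusion and exclusion. For $j\ge2$, purity and Proposition \ref{betti} give
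\[
\sum_{\xi}\sum_{|\bj|=j\deg v}|\omega_v(\xi,\bj)|\ll\sum_{i<j}\dim W_j^i|v|^{i/2}\ll e^{\epsilon j}(|v|^{1/2}/\theta)^{j-1}\ll|v|^{(1-\delta)(j-1)}.
\]
The sum $\sum_v\sum_{j\ge2}|v|^{-1-\delta(j-1)+\delta j/3}$ converges, which proves the bound.
\end{proof}

\section{Connected Components of Hurwitz Schemes}

In this section we show that $A_\cP(\bk)$ is bounded and converges for a full problem. We then find a case in which the limit is positive.

For a finite rack $R$, let $\CHur^R$ be the Hurwitz space of tuples that generate $R$. For an orbit $R'\subset R$, let $R/R'$ be the quotient of $R$ by the action of $R'$.

\begin{thm}[{Landesman--Levy \cite[Theorem 1.4.1]{LL1}, \cite[Theorem 1.4.6]{LL2}}]\label{LL}
There are constants $I,J$, depending only on $|R'|$ and the orders of its elements acting on $R$, with the following property. Suppose that the number of entries from $R'$ exceeds $Ii+J$. Then appending an element of $R'$ induces an isomorphism on $H_i(\CHur^R)$, and each component of $\CHur^R$ maps to its image in $\CHur^{R/R'}$ by an isomorphism on rational $H_i$.
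\end{thm}

The Galois group acts on the $M$-classes in $c$ through $\pi$, twisted by the inverse cyclotomic character. This defines a finite \'etale cover $\tilde U\to U$, whose geometric components correspond to the $G$-classes in $c$. Let $\cC_U(\bk)$ parametrize finite subsets of $\tilde U$ that inject into $U$ and have $k_C$ points on the component $C$. It is geometrically connected, and recording inertia gives a map $\cH_\cP(\bk)\to\cC_U(\bk)$. Let $\Pi_\cP(\bk)$ be the set of geometric components of $\cH_\cP(\bk)$ that consist of surjective lifts.

\begin{lemma}\label{stable}
There is a constant $\kappa\ge2$, independent of $q$, such that the following hold when $w\ge0$ and $\min\bk>\kappa(w+m)$.
\begin{enumerate}
\item[(i)] Each component in $\Pi_\cP(\bk)$ maps to $\cC_U(\bk)$ by an isomorphism on $H^i(-,\bar{\mathbb Q}_\ell)$ for $i\le w$.
\item[(ii)] For rational $\bk$, the set $\Pi_\cP(\bk)$ with its Frobenius action depends only on $\bk\bmod\nu$.
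\item[(iii)] Suppose that $M$ is presented by the generators $c$, their conjugation relations, and the relations $g^{\nu_0}=1$ for some $\nu_0$. Then $|\Pi_\cP(\bk)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We work over $\C$. With $h_l$ as in \eqref{eq:tuples}, put $\hat h_1=(h_1,1)$ and $\hat h_l=(h_l,0)$ for $l>1$, in $G\times\Z/\nu$. Let $\hat G$ be generated by these elements and $M\times0$. Let $R$ be the disjoint union of $c$ and copies $R_1,\dots,R_{m-1}$ of $\hat G$. The group $\hat G$ acts by conjugation on $c$ and by left multiplication on each $R_l$. Put $\phi(g)=(g,0)$ on $c$ and $\phi(a)=a\hat h_la^{-1}$ on $R_l$. Then $y\triangleright y'=\phi(y)y'$ makes $R$ a rack. When all classes of $c$ occur, a tuple \eqref{eq:tuples} is surjective exactly when it generates $R$.

Let $Z\subset\CHur^R$ be the component of such a tuple, and let $Z'$ be its image in $\CHur^{R/M}$. Apply Theorem \ref{LL} successively to the classes in $c$. It shows that the kernel $\mathcal R$ of the trace map of local systems for $Z\to Z'$ has no homology in degrees at most $w+m$.

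We now fix the positions $x_1,\dots,x_{m-1}$ of the entries from the $R_l$. The $\Z/\nu$-coordinate of the entry from $R_2$ defines a $\nu$th root of $x_2-x_1$ on $Z'$. The $\nu$th power of the full twist acts trivially on tuples. Translation and scaling therefore identify $Z$ and $Z'$, compatibly, with products of $\C\times\C^*$ and their fibres. So fixing $x_1$ and $x_2$ preserves the vanishing. If $m\le2$, only translation is needed.

For $l\ge3$, the point $x_l$ ranges over a punctured plane $X$ with nonzero Euler characteristic. The Leray spectral sequence has two columns. If the total homology vanishes through degree $d$, then the fibre homology in any degree below $d$ is an acyclic local system on $X$, and is therefore zero. Fixing $x_l$ thus costs at most one degree. At the end, $\cC_U(\bk)$ is a component of the fibre of $Z'$, and $\mathcal R$ has no homology on it through degree $w$. This proves (i). In degree zero, it identifies $\Pi_\cP(\bk)$ with the set of components $Z$ above $Z'$ whose product in $G$ is $h_\infty$.

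(ii) In the monoid of braid orbits, $[g]^\nu$ is central for $g\in c$. The relation $[y][g]^\nu=[y\triangleright g]^\nu[y]$ shows that its effect on a generating tuple depends only on the $G$-class of $g$. By Theorem \ref{LL} for $R$ and $R/M$, appending it gives a bijection between the sets $\Pi_\cP$.

These bijections have an algebraic description. Take a lift with branch divisor $D$ and a point $x\in U-D$. Near $D+\nu x$, the decomposition in Lemma \ref{factor} has a piece given by this lift and the local tuple $(g,\dots,g)$. That piece lies in the new component. Constant tuples describe the cyclic local covers with all inertia generators equal, which is a Galois-invariant condition. So Frobenius carries the bijection for one class to the bijection for its Frobenius translate. The bijections commute, and (ii) follows.

(iii) By Theorem \ref{LL} we may test equality of components after inverting the central element $\prod_{g\in c}[g]^\nu$. Then all $[g]$ are invertible. The relation $[g][a]=[ga][g]$ puts a tuple \eqref{eq:tuples} in the form $y\,[1]\cdots[1]$, where $y$ is a word in the $[g]^{\pm1}$ and there is one factor $[1]$ from each $R_l$. The image of $y$ in $M$ is determined by $h_\infty$. Two such words therefore differ by a product of the central elements $[g]^{\pm\nu_0}$. As in (ii), the effect of each of these depends only on the $G$-class of $g$. If the types agree, the product has no effect.
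\end{proof}

Let $n_v$ be the number of places of $\tilde U$ above $v$ with the same degree as $v$. For a connected component of $\tilde U$ with constant field $\F_{q^f}$, multiply its zeta function by $1-(qu)^f$ and evaluate at $u=1/q$. Let $\Res(\tilde U)$ be the product of these values, and put
\[
\Phi_U=\Res(\tilde U)\prod_{v\in U}\Big(\big(1+n_v/|v|\big)\prod_{y\mid v}\big(1-1/|y|\big)\Big),
\]
where $y$ runs over places of $\tilde U$. Removing $v$ from $U$ divides $\Phi_U$ by $1+n_v/|v|$.

Form the generating function of $|\cC_U(\bk)(\F_q)|$, with one variable for each connected component of $\tilde U$. It is the product of their zeta functions and an Euler product that is bounded, uniformly in $q$, when the variables have size at most $q^{-2/3}$. Cauchy's estimate gives $|\cC_U(\bk)(\F_q)|=q^k(\Phi_U+O_m(q^{-\min\bk/3}))$. Now use Lemma \ref{stable}(i), the trace formula and Deligne's bound. For a full problem with $\min\bk>\kappa(w+m)$ we get
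\begin{equation}\label{eq:largeq}
A_\cP(\bk)=|\Pi_\cP(\bk)^{\Frob}|\;\Phi_U\prod_{v\in S}|\Aut\xi_v|^{-1}+O_{k,m}(q^{-(w+1)/2}),
\end{equation}
with a constant independent of $q$.

We will use \eqref{eq:largeq} over $\F_Q$, where $Q=q^s$ and $s\to\infty$. Here $s\equiv1$ modulo a sufficiently divisible integer depending on $\cP$, so that the places of $S$, the local lifts and all finite Frobenius actions are unchanged. For such $s$, the trace formula expresses $I_\cP(\bk)$ over $\F_Q$ as a finite sum $\sum n_\alpha\alpha^s$. We say that a term has \emph{depth} $w$ if $|\alpha|=q^{-w/2}$. If a finite sum of this kind is $O(Q^{-(w+1)/2})$, then its parts of depth at most $w$ vanish on the whole progression, including at $s=1$.

Let $I_{\cP,w}(\bk)$ be the value at $s=1$ of the part of depth $w$. It comes from $H_c^{2k-i}$ with $i\le w$. Thus $I_\cP(\bk)=\sum_{w\ge0}I_{\cP,w}(\bk)$, and Proposition \ref{betti} gives
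\begin{equation}\label{eq:depth}
|I_{\cP,w}(\bk)|\le C^me^{\epsilon k}q^{-2\delta w}.
\end{equation}

\begin{lemma}\label{reduce}
There is a constant $\kappa_1$ with the following property. Let $\cP$ be full, and let $J$ be a nonempty Frobenius-stable set of classes in $c$. Let $\bk\equiv\bk'\bmod\nu$ agree outside $J$, and suppose that their entries in $J$ exceed $\kappa_1(w+m+\sum_{C\notin J}k_C)$. Then $I_\cP(\bk)$ and $I_\cP(\bk')$ have the same parts of depth at most $w$.
\end{lemma}

\begin{proof}
Work over $\F_Q$, with constants independent of $s$, and use the first identity of Lemma \ref{sieve}. The terms with $\deg E=d$ and given $\bj$ contribute $O(Q^{-(|\bj|-d)/2})$. Since $d\le|\bj|/2$, the terms with $|\bj|>2w$ contribute $O(Q^{-(w+1)/2})$.

In each remaining term, fix the branch points whose classes are outside $J$. Fix also the reduction of the solution modulo the normal subgroup $M'$ generated by the classes in $J$, and the $M'$-classes of all local lifts. This partitions the solutions among full problems for $M'$, each with at most $m+w+\sum_{C\notin J}k_C$ geometric punctures. The list of problems is the same for $\bk$ and $\bk'$. The absolute values of their normalized coefficients have bounded sum. By \eqref{eq:largeq} and Lemma \ref{stable}(ii), the two counts for each problem agree up to $O(Q^{-(w+1)/2})$.
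\end{proof}

\begin{prop}\label{limit}
Let $\cP$ be full.
\begin{enumerate}
\item[(i)] $A_\cP(\bk)\ll e^{\epsilon m}$, uniformly in $\bk$.
\item[(ii)] There are numbers $A^\infty_\cP(\bk)$, depending on $\bk$ only modulo $\nu$, and constants $C,\delta'>0$, such that
\[
|A_\cP(\bk)-A_\cP^\infty(\bk)|\le C^me^{-\delta'\min\bk}.
\]
\item[(iii)] If $\xi$ is an unramified local lift at $v\in U$, then $A_\cP^\infty=|\Aut\xi|\,(1+n_v/|v|)\,A^\infty_{\cP(v,\xi)}$.
\end{enumerate}
Parts (i) and (ii) also hold for $I$.
\end{prop}

\begin{proof}
Given $\bk$ and $w$, order the Frobenius orbits of classes by $k_C$. Take the largest final segment $J$, possibly empty, that satisfies the inequality of Lemma \ref{reduce}. By induction, the entries outside $J$ are $O(w+m)$. Reducing the entries in $J$ gives a type $\bk'$ with $|\bk'|\ll w+m$ and the same parts of depth at most $w$. Applying \eqref{eq:depth} to $\bk'$, with $\epsilon$ small, yields
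\begin{equation}\label{eq:uniform}
|I_{\cP,w}(\bk)|\le C^mq^{-\delta w}\qquad\text{for all }\bk.
\end{equation}
Choose $w\ll m$ so large that the parts of depth above $w$ contribute $O(1)$. Then $I_\cP(\bk)=I_\cP(\bk')+O(1)$ with $|\bk'|\ll m$. The last assertion of Lemma \ref{sieve} now gives (i) for $I$. Part (ii) for $I$ follows from \eqref{eq:uniform} and Lemma \ref{reduce}, with $J$ the set of all classes.

Insert these estimates in the second identity of Lemma \ref{sieve}. Part (i) for $A$ follows at once. For (ii), use (ii) for $I$ when $|\bj|\le\eta\min\bk$, with $\eta$ small, and use (i) for the remaining terms. By dominated convergence, both identities of Lemma \ref{sieve} also hold for the limits.

For (iii), the scheme $\cH_{\cP(v,\xi)}(\bk)$ is the space of framings at $v$ over the dense open part of $\cH_\cP(\bk)$ that is unramified at $v$. Moving a branch point around a geometric point above $v$ changes the framing there by the inertia generator of the branch point. For a surjective lift in which all classes occur, every element of $c$ arises in this way, by varying the path. Since $c$ generates $M$, the two problems have the same Frobenius set $\Pi$. The same holds after adding a collision datum away from $v$.

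Let $I'_\cP$ be the first sum in Lemma \ref{sieve}, restricted to $v\notin E$. It is a finite combination of shifted functions $I_{\cP(v,\xi')}$, so its depth parts stabilize and decay geometrically. By \eqref{eq:largeq}, over $\F_Q$ the identity
\[
I'^{\,\infty}_\cP=|\Aut\xi|\,(1+n_v|v|^{-s})\,I^\infty_{\cP(v,\xi)}
\]
holds depth by depth. Sum it at $s=1$. Applying the result to each $\cP(\e)$ with $v\notin E$, and sieving away from $v$, gives (iii).
\end{proof}

\begin{prop}\label{positive}
Suppose that $M$ has a presentation as in Lemma \ref{stable}(iii), and that $\pi$ has a lift $\rho_0$. Then $A^\infty_\cP(\bk)>0$ for some full problem $\cP$ with this $\pi$ and some $\bk$.
\end{prop}

\begin{proof}
Let $S$ contain $\infty$, the ramified places of $\rho_0$, and all places of degree at most a constant $d_0$ chosen below. Use the restrictions of $\rho_0$ as local lifts. Add places with unramified local lifts to make the problem $\cP$ full, which Chebotarev's theorem allows. By the first identity of Lemma \ref{sieve}, it suffices to prove $I^\infty_\cP(\mathbf 0)\ne0$.

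Geometrically, $\rho_0$ gives a point of $\cH_\cP(\mathbf 0)$. Append many blocks $[g]^\nu$ for every $g\in c$. These blocks are central, so any prescribed short tuples can be braided out of them while the rest still generates. Hence, if $\omega(\e)\ne0$ and $\bk\equiv\mathbf 0\bmod\nu$ has large entries, the set $\Pi_{\cP(\e)}(\bk-\bj)$ is nonempty. By Lemma \ref{stable}(iii) it has exactly one element. Lemma \ref{sieve} and \eqref{eq:largeq} now give, depth by depth over $\F_Q$,
\begin{equation}\label{eq:euler}
I^\infty_\cP(\mathbf 0)\prod_{v\in S}|\Aut\xi_v|=\Res(\tilde U)\prod_{v\in U}R_v,
\end{equation}
where
\[
R_v=\prod_{y\mid v}\Big(1-\frac1{|y|}\Big)\Big(1+\frac{n_v}{|v|}+\frac1{|M|}\sum_{j\ge2}|v|^{-j}\sum_{\sigma\mapsto\pi(\Frob_v)}\tr(F_\sigma\mid W_j)\Big).
\]

For small $q$ we cannot simply expand this product and sum at $s=1$, so we use analytic continuation. To a formal series $\varphi=\sum_w\varphi_w(s)$, graded by depth, associate $\varphi[z]=\sum_w\varphi_w(1)z^w$. This is a ring homomorphism to $\C((z))$. By \eqref{eq:uniform}, the left side of \eqref{eq:euler} gives a function $F(z)$ holomorphic on $|z|<q^\delta$. We must show that $F(1)\ne0$.

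The factor $R_v=R_{d,\chi}$ depends only on $d=\deg v$ and the class $\chi$ of $\pi(\Frob_v)$. Let $N_{d,\chi}(s)$ count the places of $U_{\F_Q}$ with these invariants. By the trace formula and M\"obius inversion it is a finite exponential sum, and $|N_{d,\chi}[z]|\ll_U(q/|z|^2)^d$ on the punctured disc. Equation \eqref{eq:euler} becomes
\begin{equation}\label{eq:exp}
F(z)=\Res(\tilde U)[z]\,\exp\sum_{d,\chi}N_{d,\chi}[z]\log R_{d,\chi}[z].
\end{equation}
Put $y=(|z|/\sqrt q)^d$, so that $y<\theta q^{-\delta}$. By purity and Proposition \ref{betti}, the function $R_{d,\chi}[z]$ is holomorphic on the disc and
\[
|R_{d,\chi}[z]-1|\ll y^4+\sum_{j\ge2}\sum_{i<j}\dim W_j^i\,y^{2j-i}\ll y^3.
\]
The constant is independent of $U$. Choose $d_0$ so that this bound is at most $1/2$ for $d>d_0$. The terms with $d>d_0$ in \eqref{eq:exp} are then holomorphic and $O_U((|z|/\sqrt q)^d)$, so their sum is holomorphic on the disc. The factor $\Res(\tilde U)[z]$ has no zeros there, by Weil's bound.

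Continue \eqref{eq:exp} along a path from $0$ to $1$ that ends in a line segment and avoids the zeros of the $R_{d,\chi}[z]$ with $d\le d_0$, except possibly at $1$. Since $U$ has no places of these degrees, $N_{d,\chi}[1]=0$. The corresponding terms are therefore $O(|z-1|\,|\log|z-1||)$ as $z\to1$. The exponent in \eqref{eq:exp} has a finite limit, and so $F(1)\ne0$.
\end{proof}

\section{Malle's Conjecture}

In this section we first remove the fullness condition and construct enough extensions. We then prove Theorem \ref{main} and its corollaries.

Keep the notation of Section 3, and let $b$ be the number of Frobenius orbits of classes in $c$. For an arbitrary problem $\cP$, let $A^*_\cP(\bk)$ be the contribution of surjective solutions to $A_\cP(\bk)$. Put $B_\cP(k)=\sum_{|\bk|=k}A^*_\cP(\bk)$.

\begin{lemma}\label{upper}
We have $B_\cP(k)\ll e^{\epsilon m}(k+1)^{b-1}$. Moreover, $B_\cP(k)/k^{b-1}$ converges in each residue class modulo an integer independent of $\cP$.
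\end{lemma}

\begin{proof}
Let $d$ be divisible by $|N|$. A \emph{marking} $\by$ of degree $d$ is a family of distinct places $y_g$ of $U$ of degree $d$, indexed by $g\in G$. Each $y_g$ is equipped with a prime of the field cut out by $\pi$, at which Frobenius equals $gM$. Give $y_g$ the unramified lift $\xi_g$ with Frobenius $g$. The resulting problem $\cP(\by)$ is full. By Chebotarev's theorem with Weil's error term, we can fix a marking $\by'$ of degree $O(\log(m+1))$.

Take $d\ll\log(k+m+1)$, greater than the degree of $\by'$, with $q^d$ a large multiple of $(k+m)^3$. The same theorem shows that a surjective solution of $\cP$ solves $\cP(\by)$ for a proportion of the markings of degree $d$ that is bounded below. This proportion tends to $\prod_g|\Aut\xi_g|^{-1}$ as $k\to\infty$, uniformly in the solution. In particular $A^*_\cP(\bk)\ll\max_\by A_{\cP(\by)}(\bk)$. Proposition \ref{limit}(i) gives
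\begin{equation}\label{eq:edge}
A^*_\cP(\bk)\ll e^{\epsilon m}(k+1)^\epsilon.
\end{equation}

Apply Proposition \ref{limit}(iii) to compare both $\cP(\by)$ and $\cP(\by')$ with $\cP(\by,\by')$. We find
\[
A^\infty_{\cP(\by)}\prod_{v\in\by}(1+n_v/|v|)=A^\infty_{\cP(\by')}\prod_{v\in\by'}(1+n_v/|v|)\ll e^{\epsilon m}.
\]
By Proposition \ref{limit}(ii), we therefore have $A^*_\cP(\bk)\ll e^{\epsilon m}$ whenever $\min\bk$ exceeds a suitable multiple of $m+\log(k+1)$. There are $O((k+1)^{b-1})$ rational types of size $k$. If $b\ge2$, only $O((m+\log(k+1))(k+1)^{b-2})$ of them fail this inequality. If $b=1$, failure implies $k\ll m$. In either case \eqref{eq:edge} completes the upper bound.

For fixed $\cP$, the same identities show that $A^*_\cP(\bk)$ converges in each class modulo $\nu$ as $k\to\infty$ with $\min\bk\ge(\log k)^2$. The other types contribute $o(k^{b-1})$, by \eqref{eq:edge}. The number of rational types of size $k$ in a class modulo $\nu$ is eventually a quasi-polynomial of degree at most $b-1$. This proves convergence.
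\end{proof}

We return to the groups $G\le N\le S_n$ of the introduction.

\begin{prop}\label{lower}
Let $c$ be any closed set with $q>\gamma(c)^2$. Let $M=\langle c\rangle$, and let $b$ be the number of orbits of $C\mapsto\tau^{-1}C^q\tau$ on the $G$-classes in $c$. Suppose that some $\rho_0:\Gamma_K\to N$ induces $\tau$ and has geometric image $G_0$ with $G_0M=G$. Then there is a finite set of places $S$ with the following property. For large $k$, there are $\gg q^kk^{b-1}$ $N_G$-extensions inducing $\tau$ that have at most $k$ geometric branch points outside $S$, all with inertia in $c$.
\end{prop}

\begin{proof}
Put $\nu_0=|G|$ and
\[
\tilde M=\big\langle[g],\ g\in c\ \big|\ [g][h][g]^{-1}=[ghg^{-1}],\ [g]^{\nu_0}=1\big\rangle.
\]
This is a central extension of $M$ with finitely many torsion generators, so it is finite by Schur's theorem. Its Sylow $p$-subgroup is central, hence a direct factor. That factor is trivial because the generators have order prime to $p$.

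Let $\Gamma\le N\times(\Z/\nu_0)^*$ be the image of the homomorphism $\pi$ formed from $\rho_0$ and the cyclotomic character. The defining relations show that
\[
(u,a)\cdot[g]=[ug^{1/a}u^{-1}]^a
\]
defines an action of $\Gamma$ on $\tilde M$. It lifts conjugation by $u$ on $M$. We obtain a homomorphism
\[
\tilde N=\tilde M\rtimes\Gamma\longrightarrow N,\qquad(x,(u,a))\longmapsto\bar xu.
\]
The groups $\tilde M\le\tilde M\rtimes G_0\le\tilde N$ and the set $\tilde c=\{[g]\}$ satisfy the hypotheses of Section 3. Indeed, $\tilde c\to c$ is an isomorphism of racks compatible with the twisted Frobenius action, so $\gamma$ and $b$ are unchanged. The section $\Gamma\to\tilde N$ lifts $\pi$.

Propositions \ref{positive} and \ref{limit} give a full problem with $\gg q^{|\bk|}$ solutions for every $\bk$ with large entries in some class modulo the period. There are $\gg k^{b-1}$ such types with $k-O(1)\le|\bk|\le k$. The solutions map to $N_G$-extensions of the required kind.

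Two solutions with the same image differ by a cocycle with values in $\ker(\tilde M\to M)$. This cocycle is tame. It is unramified on $U$ because $\tilde c\to c$ is injective. There are finitely many such cocycles, independently of $k$, which proves the bound.
\end{proof}

\begin{lemma}\label{solvable}
Let $M\le G$ be normal in $N$, with $G/M$ solvable. For every $\tau$ there is a homomorphism $\rho_0:\Gamma_K\to N$ that induces $\tau$ and whose geometric image $G_0$ satisfies $G_0M=G$.
\end{lemma}

\begin{proof}
A minimal subgroup $N_1$ with $N_1M=N$ meets $M$ inside its Frattini subgroup, so $N_1\cap G$ is solvable. Replacing $N$ by $N_1$, we may assume that $G$ is solvable and $M=1$. We use induction on $|N|$.

Let $F$ be the Fitting subgroup of $G$. If $F=G$, start with the constant homomorphism that sends Frobenius to a lift of $\tau$. Otherwise, Gasch\"utz's theorem shows that $F$ is not contained in the Frattini subgroup of $N$. It therefore has a proper supplement, and we start with the homomorphism that induction gives for this supplement. It remains to enlarge the geometric image by the Sylow subgroups $P$ of $F$, one at a time.

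Let $\Gamma$ be the current image. Over a global field, every finite split embedding problem with nilpotent kernel has a proper solution (Shafarevich; see \cite[\S9.6]{NSW}). So the current homomorphism lifts to a surjection onto $(P\times P)\rtimes\Gamma$. Its geometric image meets $P\times P$ in a normal subgroup with cyclic quotient. As $P$ has prime power order, this subgroup maps onto at least one factor. Project to that factor and compose with $P\rtimes\Gamma\to N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be the set of elements of minimal index $\alpha=1/a(G)$, and let $M=\langle c\rangle$. An $N_G$-extension $\rho$ determines a lifting problem $\cP$. Here $\pi=\rho\bmod M$, the set $S$ consists of $\infty$ and the places with inertia generator outside $c\cup\{1\}$, and $\xi_v=\rho|_v$. Ramification is tame, so the discriminant has norm $q^{\alpha k+r(\cP)}$ with $r(\cP)\ge(\alpha+1)(m-1)$. Summing over the problems that arise in this way gives
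\[
\cZ_\tau(q^R)=|M|\sum_\cP\ \sum_{\alpha k+r(\cP)<R}q^kB_\cP(k).
\]
For given $m$ there are at most $q^m$ sets $S$. For each $S$ there are $O(e^{\epsilon m})$ choices of $\pi$, by Theorem \ref{fibre}, and at most $|N|^{2|S|}\ll e^{\epsilon m}$ choices of local lifts. Lemma \ref{upper} yields
\[
\cZ_\tau(q^R)\ll q^{R/\alpha}R^{b_\tau-1}\sum_{m\ge1}q^{-m/\alpha}e^{3\epsilon m}.
\]
The series converges for small $\epsilon$, which proves the upper bound. Dominated convergence and the second part of Lemma \ref{upper} give convergence in residue classes. If one extension inducing $\tau$ exists, use it as $\rho_0$ in Proposition \ref{lower}. The extensions produced there have discriminant norm at most $q^{\alpha k+O(1)}$. This gives the lower bound and proves (i).

For (ii), apply Lemma \ref{solvable} to $\langle c'\rangle$, and then Proposition \ref{lower} to $c'$. This gives an extension for every $\tau$. Summing (i) over $\tau$ gives \eqref{eq:T}.
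\end{proof}

\begin{proof}[Proof of Corollaries \ref{allq} and \ref{ranges}]
In $\B$ we have $x_g^2=0$, and $x_gx_h=-x_hx_g$ when $g$ and $h$ commute. So $\B$ is spanned by ordered products of words, one from each component of the noncommuting graph, in which no two adjacent letters are equal. Hence $\gamma(c)\le\mu-1$, and $\B$ is finite-dimensional if $\mu=1$. This proves the commuting case of Corollary \ref{allq} and Corollary \ref{ranges}(a). Taking $c'=G-\{1\}$ proves Corollary \ref{ranges}(c).

If $c$ consists of transpositions, then $\langle c\rangle$ is a product of symmetric groups, and the factors can be treated separately. The Nichols algebras of the transpositions in $S_2$, $S_3$, $S_4$ and $S_5$ have dimensions $2$, $12$, $576$ and $8294400$; see \cite{Ve,AAH} for these results of Fomin--Kirillov, Milinski--Schneider and Gra\~na. This finishes Corollary \ref{allq}.

For general $d$, the relations $x_{ij}x_{jd}+x_{id}x_{ij}+x_{jd}x_{id}=0$ and the anticommutation relations move all letters involving $d$ to the left. Words in those $d-1$ letters have growth rate at most $d-2$, since the squares of the letters vanish. Induction on $d$ gives $\gamma(c)\le d-2$, which proves Corollary \ref{ranges}(b).
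\end{proof}

\end{document}
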